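\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dual}[1]{\langle #1\rangle}

\begin{document}
\title[Strange attractors in exterior domains]{Strange attractors and universality for the Navier-Stokes system in exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Navier-Stokes system in an exterior domain, with a constant velocity at infinity and with data that do not depend on time. We prove that this system is universal. Given any smooth vector field on $\R^n$, one can choose the obstacle and a stationary force so that, for an open set of initial data, finitely many averages of the velocity obey the corresponding differential equation up to an arbitrarily small error that does not grow in time. The force can be replaced by a stationary tangential velocity of the boundary. As a consequence, the autonomous Navier-Stokes system can have a strange attractor. It attracts an open set of initial data, every motion in this set is exponentially unstable, and the topological entropy is positive. The key ideas are a homogenization that produces an arbitrary friction matrix, of either sign, and an $L^{3,\infty}$-estimate that is uniform in time and in the microstructure.
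\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sect1}

\subsection{Purposes}
Our aim is twofold. We show that an exterior Navier-Stokes flow with stationary data can reproduce any finite-dimensional dynamics. We then deduce that such a flow can have a strange attractor.

Let $\Omega\subset\R^3$ be a smooth exterior domain and let $u_\infty\in\R^3$. We consider
\begin{equation}\label{NS}
\begin{cases}
\partial_tu-\Delta u+(u,\nabla)u+\nabla p=f,\quad \nabla\cdot u=0&\text{in }\Omega\times(0,\infty),\\
u|_{\partial\Omega}=a,\quad \lim_{|x|\to\infty}u=u_\infty,\quad u|_{t=0}=u_0,
\end{cases}
\end{equation}
where the force $f=f(x)$ and the boundary velocity $a=a(x)$ are independent of time.

For small data the long-time behavior of \eqref{NS} is well understood. Koba \cite{Kob} treated $a=0$ and $f=\nabla\cdot F$. He proved that a stationary solution which is close to $u_\infty$ in $L^{3,\infty}$ is asymptotically stable under perturbations that are small in $L^{3,\infty}$ and belong to the closure of the test fields. His paper continues the work of Heywood \cite{Hey}, Borchers and Miyakawa \cite{BM}, and Kozono and Yamazaki \cite{KY}; see \cite{Pal} for a recent account. In these results the attractor is one point.

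What can replace this point when the smallness is dropped? Ruelle and Takens \cite{RT} proposed in 1971 that viscous flows under stationary conditions develop strange attractors. Proving that such attractors exist in hydrodynamics is one of the problems in the list of Yudovich \cite{Yud}. We prove that they exist for \eqref{NS}. Two definitions are needed.

\begin{definition}[Configurations]\label{def:conf}
A \emph{configuration} is a quadruple $(\Omega,f,a,U)$. Here $\Omega$ is the complement of finitely many disjoint closed balls, and $U\in C^\infty(\overline\Omega)$ is a solenoidal field with $U=a$ on $\partial\Omega$ and $U=u_\infty$ outside a bounded set. The configuration is
\begin{itemize}
\item of \emph{type} (F) if $a=0$ and $f\in C_0^\infty(\Omega)$;
\item of \emph{type} (B) if $f=0$ and $a$ is tangent to $\partial\Omega$.
\end{itemize}
\end{definition}

Let $V$ be the space of solenoidal fields in $H^1_0(\Omega)$. For $u_0\in U+V$ the system \eqref{NS} has a unique maximal strong solution $u=U+v$ with $v\in C([0,T_*);V)$. It is smooth for $t>0$, and $T_*=\infty$ unless $\|v(t)\|_{L^4}$ becomes unbounded; see \cite{Soh}. We put
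\[
\|v\|_{\X}:=\|v\|_{L^{3,\infty}}+\|v\|_{L^4},\qquad \|F\|_{\Y}:=\|F\|_{L^{3/2,\infty}}+\|F\|_{L^2}.
\]

\begin{definition}[Realization]\label{def:real}
Let $X:\R^n\to\R^n$ be smooth and let $r,\eps>0$. A configuration \emph{realizes $X$ with radius $r$ and error $\eps$} if there are
\begin{itemize}
\item numbers $\tau,\rho,C>0$,
\item a map $\Pi v=(\dual{v,\psi_i})_{i=1}^n$, where the $\psi_i\in L^2(\Omega)$ have bounded support,
\item a smooth map $\iota:\R^n\to V$ with $\Pi\iota=\mathrm{id}$,
\end{itemize}
with the following properties. For $|\xi_0|\le r$ and $\zeta\in V$ with $\|\zeta\|_{H^1}<\rho$, let $U+v$ be the maximal strong solution with $v(0)=\iota(\xi_0)+\zeta$. Set
\[
\xi(s):=\Pi v(\tau s),\qquad e(s):=\xi'(s)-X(\xi(s)).
\]
\begin{enumerate}
\item[(R1)] As long as $|\xi|\le r$, the function $\xi$ is $C^1$, $\|v\|_\X\le C$, and $|e|\le\eps$. In particular, the solution exists as long as $|\xi|\le r$.
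\item[(R2)] Let $\tilde\xi,\tilde e$ correspond to another point $\tilde\xi_0$ and the same $\zeta$. As long as $|\xi|\le r$ and $|\tilde\xi|\le r$,
\[
|e(s)-\tilde e(s)|\le\eps\max_{[0,s]}|\xi-\tilde\xi|.
\]
\end{enumerate}
\end{definition}

Thus the error is small both in size and in its Lipschitz dependence on the past, on time intervals of any length.

\subsection{Main Results and Key Ideas}
Our two main results are the following.

\begin{theorem}[Universality]\label{thm1}
Let $u_\infty\in\R^3$, let $X$ be a smooth vector field on $\R^n$, and let $r,\eps>0$. Then $X$ is realized with radius $r$ and error $\eps$ by a configuration of type {\rm(F)}, and also by a configuration of type {\rm(B)}.
\end{theorem}

By a \emph{chaotic hyperbolic attractor} of $X$ we mean a compact, invariant, asymptotically stable set $\Lambda$ without equilibria that carries a hyperbolic splitting $E^s\oplus\R X\oplus E^u$ with $E^u\ne0$ at every point. An example is the suspension of the Smale-Williams solenoid \cite[Section 17.1]{KH}, embedded in some $\R^n$ with contraction in the normal directions.

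\begin{theorem}[Strange attractors]\label{thm2}
Let $u_\infty\in\R^3$, let $\Lambda$ be a chaotic hyperbolic attractor of a smooth field $X$, and let $\eta>0$. For each of the types {\rm(F)} and {\rm(B)} there are a configuration, $\Pi$ and $\tau$ as above, a nonempty open set $\mathcal U\subset U+V$, and constants $c,\mu,\sigma>0$ such that the following hold.
\begin{enumerate}
\item[(i)] The solutions with $u_0\in\mathcal U$ are global and smooth, and $\|u(t)-u_\infty\|_\X$ is bounded uniformly in $t$ and $u_0$. For each of them there are an orbit $\gamma$ in $\Lambda$ and an increasing homeomorphism $\alpha$ of $[0,\infty)$ such that
\[
|\xi(s)-\gamma(\alpha(s))|\le\eta\qquad\text{for all }s\ge0.
\]
\item[(ii)] Every $u_0\in\mathcal U$ lies on a smooth arc $\theta\mapsto u_0^\theta\in\mathcal U$ along which
\[
\max_{[0,s]}|\xi^\theta-\xi^{\theta'}|\ge\min\{\sigma,\ c\,\mathrm e^{\mu s}|\theta-\theta'|\}\qquad\text{for all }s\ge0.
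\]
In particular, no solution starting in $\mathcal U$ is stable.
\item[(iii)] Let $\mathcal A$ be the set of all limits in $C_{loc}([0,\infty);L^2_{loc}(\overline\Omega))$ of sequences $u_j(t_j+\cdot)$, where $u_j$ are solutions with $u_j(0)\in\mathcal U$ and $t_j\to\infty$. Then $\mathcal A$ is compact, is invariant under time shifts, and attracts the solutions from $\mathcal U$ uniformly. Its elements extend to solutions defined for all $t\in\R$. The time-one shift on $\mathcal A$ has positive topological entropy.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) In type (F) we have $f=\nabla\cdot F$ in $\Omega$ for some $F\in C_0^\infty(\R^3)$, because the mean of $f$ can be cancelled inside one of the balls. So this is exactly the system of \cite{Kob}.

(ii) In type (B) there is no force. The flow is driven by steadily sliding walls, as in the Taylor-Couette experiment.

(iii) Theorem \ref{thm1} applies to the Lorenz system \cite{Lor}. Since that system has a trapping region, (R1) and (R2) then hold for all time.

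(iv) The obstacle depends on $X$ and has many components. We do not prove chaos for a prescribed obstacle, or with $f=0$ and $a=0$ at the same time. We also do not claim that $\mathcal A$ is homeomorphic to $\Lambda$.
\end{remark}

Let us compare these theorems with earlier work. For the exterior problem, bifurcation to periodic flow has been proved under spectral hypotheses; see Galdi \cite{Gal16}. Other results on complicated dynamics use time-dependent forcing. Examples are the strange attractors of periodically kicked parabolic equations \cite{LWY}, the chaos of particle paths under random forces \cite{BBP}, and the forces of \cite{OAI} that make a Navier-Stokes flow carry out a computation.

Universality of autonomous equations is known in other settings. Pol\'a\v cik \cite{Pol} obtained it for scalar parabolic equations. Tao \cite{Tao} and Torres de Lizaur \cite{TdL} obtained it for the Euler equations on specially constructed manifolds of high dimension. The closest result is due to Vakulenko \cite{Vak}. He realized all structurally stable dynamics in the two-dimensional Oberbeck-Boussinesq model, by adjusting the heat source, the gravity and the boundary conditions. We know of no earlier proof of a strange attractor for the Navier-Stokes equations themselves with time-independent data.

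Our overall plan is that of \cite{Pol,Vak}: create many neutral modes, couple them at will, and eliminate fast variables. The difficulty is that the Navier-Stokes system offers no adjustable potential, and that an exterior domain has no spectral gap. We deal with this in three steps.

First, we build a \emph{cell} whose drag points in any prescribed direction. A ball is surrounded by many weak swirling shells of widely different radii. Each shell turns the ambient velocity by a small angle, so the ball feels a stream rotated by any angle we like. A dilute array of cells acts as a friction $M(x)v$ with an \emph{arbitrary} matrix $M(x)$. The passage to the limit uses the oscillating test functions of Cioranescu and Murat \cite{CM} and Allaire \cite{All}. That small-scale stirring can destabilize large scales is familiar from \cite{FSS}.

Second, we choose $M$ so that the Stokes operator with friction is nonnegative and has a large kernel. The kernel consists of circulations along thin loops, any two of which cross at a right angle. The crossings supply arbitrary linear couplings, and the centrifugal force supplies squares. The use of a complete graph to control a multiple eigenvalue is inspired by Colin de Verdi\`ere \cite{CdV}.

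Third, we replace the center manifold theorem by an a priori estimate in $L^{3,\infty}$. It rests on the inequality of Meyer \cite{Mey} and Yamazaki \cite{Yam}, whose Oseen version is also a main tool in \cite{Kob}.

\subsection{Notation}
We write $B_R(y)$ for an open ball, $B_R=B_R(0)$, $\|\cdot\|_q=\|\cdot\|_{L^q}$, and $\dual{\cdot,\cdot}$ for the $L^2$-pairing. The subscript $\sigma$ in $C^\infty_{0,\sigma}$ and $H^1_{0,\sigma}$ means solenoidal. Fields in $V$ are extended by zero to $\R^3$. The Helmholtz projection of $\R^3$ is $P$. For a field $w$ we set
\begin{equation}\label{form}
\fb_w(v,\psi):=\int\nabla v:\nabla\psi\,dx-\int(w\otimes v+v\otimes w):\nabla\psi\,dx .
\end{equation}
This is the form of the system linearized at $w$.

\subsection{Outline of this Paper}
Section \ref{sect2} collects tools and reduces Theorem \ref{thm1} to a special family of quadratic fields. Section \ref{sect3} constructs the friction matrix. Section \ref{sect4} produces it by means of small balls. Section \ref{sect5} proves the uniform linear estimate. Theorem \ref{thm1} is proved in Section \ref{sect6} and Theorem \ref{thm2} in Section \ref{sect7}.

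\section{Preliminaries}\label{sect2}

\subsection{A Solenoidal Cut-off}
Fix $\chi\in C_0^\infty(B_4)$ equal to $1$ near $\overline{B_3}$, and an open annulus $O$ with $\operatorname{supp}\nabla\chi\subset O\Subset B_4\setminus\overline{B_3}$. Let $\mathbb B$ be the Bogovskii operator of $O$ \cite[Section III.3]{Gal11}. It is a right inverse of the divergence on functions of mean zero. It is bounded from $W^{k,q}_0(O)$ to $W_0^{k+1,q}(O)$ for $1<q<\infty$, and it preserves $C_0^\infty(O)$. If $\psi$ is solenoidal in $O$ and has zero flux, we put
\[
\cS\psi:=\chi\psi-\mathbb B(\nabla\chi\cdot\psi).
\]
Then $\cS\psi$ is solenoidal in $O$, equals $\psi$ near $\overline{B_3}$, and has support in $B_4$. Moreover $\|\cS\psi\|_{W^{k,q}(O)}\le C\|\psi\|_{W^{k,q}(O)}$. We write $\cS_{y,R}$ for the translated and dilated operator, which is the identity on $B_{3R}(y)$ and vanishes outside $B_{4R}(y)$.

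\subsection{Estimates in the Whole Space}
The kernel $\Gamma(x,t)$ of $\mathrm e^{t\Delta}P$ satisfies
\begin{equation}\label{kernel}
|\nabla^k\Gamma(x,t)|\le C_k(|x|^2+t)^{-(3+k)/2}.
\end{equation}

\begin{lemma}\label{lem:whole}
Let $c\in\R^3$ with $|c|\le1$. The constants below do not depend on $c$ or $t$.

{\rm(i)} For solenoidal $y_0$, the function
\begin{equation}\label{Ydef}
Y(t)=\mathrm e^{t(\Delta-(c,\nabla))}y_0+\int_0^t\mathrm e^{(t-s)(\Delta-(c,\nabla))}P\nabla\cdot F(s)\,ds
\end{equation}
satisfies $\|Y(t)\|_\X\le C(\|y_0\|_\X+\sup_{s\le t}\|F(s)\|_\Y)$.

{\rm(ii)} Put $G(x,t)=(|x-tc|^2+t)^{-3/2}$. For $|x|\ge1$,
\[
\sup_{t>0}G(x,t)+\int_0^\infty G(x,t)\,dt\le C|x|^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:whole}]
(i) The drift is a translation, so we may take $c=0$. The $L^{3,\infty}$-bound follows from the inequality of \cite{Mey,Yam},
\[
\Big\|\int_0^t\mathrm e^{(t-s)\Delta}P\nabla\cdot F\,ds\Big\|_{L^{3,\infty}}\le C\sup_s\|F(s)\|_{L^{3/2,\infty}}.
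\]
The $L^4$-bound follows from $\|\mathrm e^{t\Delta}P\nabla\cdot F\|_4\le C\min\{t^{-7/8},t^{-9/8}\}\|F\|_\Y$.

(ii) If $t|c|\le|x|/2$, then $G\le(|x|^2/4+t)^{-3/2}$. Otherwise
\[
G\le\Big((|x|-t|c|)^2+\frac{|x|}{2|c|}\Big)^{-3/2}.
\]
Both bounds have supremum and integral at most $C/|x|$.
\end{proof}

\subsection{Operations on Realizable Vector Fields}
Fix $u_\infty$ and one of the two types. We call $X$ \emph{realizable} if, for all $r,\eps>0$, some configuration of this type realizes it with radius $r$ and error $\eps$.

\begin{lemma}\label{lem:ops}
{\rm(i)} Realizability is preserved by invertible linear changes of variables and by limits in $C^1_{loc}$.

{\rm(ii)} Let $H$ and $G$ be smooth. Suppose that the field
\[
(\xi,z)\mapsto\big(H(\xi,z),\ \mu^{-1}(G(\xi)-z)\big)
\]
is realizable for every $\mu>0$. Then $\xi\mapsto H(\xi,G(\xi))$ is realizable.
\end{lemma}

\begin{lemma}\label{lem:quad}
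Suppose that for each $n$ there is a homogeneous quadratic map $Q:\R^{2n}\to\R^{2n}$ such that
\begin{equation}\label{Qprop}
Q_m(0,y)=q_my_m^2\ \text{ with }q_m\ne0\qquad(y\in\R^n,\ 1\le m\le n),
\end{equation}
and such that $\xi\mapsto b+A\xi+Q(\xi)$ is realizable for all vectors $b$ and matrices $A$. Then every smooth vector field is realizable.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ops}]
Part (i) is immediate from the definition.

For (ii), fix $r$ and put $r'=r+1+\max_{|\xi|\le r}|G|$. Realize the extended field with radius $r'$ and error $\mu$, with maps $\Pi',\iota'$ and error term $(e_1,e_2)$. Let $\Pi$ be the $\xi$-component of $\Pi'$, and put $\iota(\xi_0)=\iota'(\xi_0,G(\xi_0))$. Decrease $\rho$ so that $|\Pi'\zeta|\le\mu$. Below, $C$ is independent of $\mu$.

The function $\theta=z-G(\xi)$ satisfies $|\theta(0)|\le C\mu$ and
\[
\theta'=-\mu^{-1}\theta+e_2-DG(\xi)\big(H(\xi,z)+e_1\big).
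\]
For small $\mu$, a continuity argument gives $|\theta|\le C\mu<1$ as long as $|\xi|\le r$. The new error term is
\[
e=H(\xi,G(\xi)+\theta)-H(\xi,G(\xi))+e_1,
\]
so $|e|\le C\mu$.

For two solutions with the same $\zeta$, let $[\,\cdot\,]$ denote the maximum over $[0,s]$ of the modulus of the difference. The initial values of $\theta$ differ by at most $C\mu[\xi]$. Hence (R2) for the extended field gives
\[
[\theta]\le C\mu([\xi]+[\theta]),\qquad [e]\le C[\theta]+C\mu([\xi]+[\theta]).
\]
Thus $[e]\le C\mu[\xi]$, and it remains to take $\mu$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
Let $c_1,\dots,c_n\ne0$. Substitute $\xi_m=\kappa^2q_mz_m/c_m$ and $\xi_{n+m}=\kappa y_m$. The quadratic part becomes $c_my_m^2+O(\kappa)$ in the equation for $z_m$, and $O(\kappa)$ in the equation for $y$. The affine part is still arbitrary. Letting $\kappa\to0$, we realize
\[
z_m'=c_my_m^2+(\text{affine}),\qquad y'=(\text{affine}).
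\]
By another limit, some $c_m$ may vanish. Take $y_m'=\mu^{-1}(\ell_m(z)-y_m)$ with linear forms $\ell_m$, and apply Lemma \ref{lem:ops}(ii). We obtain all fields $z_m'=c_m\ell_m(z)^2+(\text{affine})$.

Among these are the systems
\[
\xi'=(\text{affine in }\xi,z),\qquad z_k'=\mu^{-1}(\ell_k(\xi)^2-z_k).
\]
Squares of linear forms span the quadratic forms. So eliminating $z$ gives every polynomial field of degree at most two.

A polynomial field of degree $d\ge3$ can be written as $H(\xi,G(\xi))$, where $G$ lists the monomials of degree $d-1$ and $H$ has degree at most $d-1$. By induction, all polynomial fields are realizable. They are dense in $C^1_{loc}$.
\end{proof}

\section{A Friction Model with a Large Kernel}\label{sect3}

In this section we design the linear operator that will be produced in Section \ref{sect4}. For fields $\phi=(\phi_1,\dots,\phi_N)$ we put
\[
Q^\phi_i(\xi):=\sum_{j,k}\xi_j\xi_k\int(\phi_j\otimes\phi_k):\nabla\phi_i\,dx.
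\]

\begin{proposition}\label{prop:model}
Let $N=2n$. There is a quadratic map $Q$ satisfying \eqref{Qprop} with the following property. For each $\eps>0$ there is a bounded measurable symmetric matrix field $M_0$ on $B_1$ such that:
\begin{enumerate}
\item[(i)] the form $\int_{B_1}(|\nabla v|^2+M_0v\cdot v)\,dx$ is nonnegative on $H^1_{0,\sigma}(B_1)$, and its kernel has an $L^2$-orthonormal basis $\phi_1,\dots,\phi_N$;
\item[(ii)] for every $N\times N$ matrix $A$ there is a bounded matrix field $M_1$ on $B_1$ with $\dual{M_1\phi_j,\phi_i}=-A_{ij}$;
\item[(iii)] the coefficients of $Q^\phi$ differ from those of $Q$ by at most $\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:model}]
\emph{Step 1: Loops.} For each pair $\{j,k\}$ of distinct indices, choose a small box
\[
C_{jk}=\{|r-r_*|<\kappa,\ |\theta|<\kappa,\ |z|<\kappa\},\qquad r_*>\kappa,
\]
in its own cylindrical coordinates. The boxes have disjoint closures in $B_1$. Call one index of the pair \emph{azimuthal} and the other \emph{radial}, according to this rule. In the pair $\{m,n+m\}$ with $m\le n$, the index $n+m$ is azimuthal. In the pair $\{m,n+m'\}$ with $m,m'\le n$ and $m\ne m'$, the index $m$ is azimuthal. In the other pairs the choice is free.

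Through each box pass two pieces of tube, parametrized by $(s,\varsigma)\in\R\times\R^2$. The azimuthal piece is $(r,\theta,z)=(r_*+\varsigma_1,s,\pm\varsigma_2)$, and the radial piece is $(r_*+s,\varsigma_1,\pm\varsigma_2)$. The signs are chosen to give positive orientation.

Join the central arcs with index $j$ into a smooth embedded closed curve in $B_1$. We do this so that the added arcs avoid the boxes and different curves meet only at the centers of the boxes. Extend the transversal frames along the curves, patch the parametrizations together, restrict $\varsigma$ to a small disc, and rescale that disc to the unit disc $\mathbb D$. This gives embeddings $\Psi_j:S^1\times\overline{\mathbb D}\to B_1$. The open tubes $T_j=\Psi_j(S^1\times\mathbb D)$ have these properties: $C_{jk}$ meets only $T_j$ and $T_k$, and $\overline{T_j}\cap\overline{T_k}$ is a compact subset of $C_{jk}$ that contains its center.

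With $d=1-|\varsigma|^2$, define
\[
\Phi_j\circ\Psi_j=c_j\,\mathrm e^{-1/d}\,\frac{\partial_s\Psi_j}{|\det D\Psi_j|},\qquad \Phi_j=0\ \text{ outside }T_j,
\]
where $c_j>0$ is chosen so that $\|\Phi_j\|_2=1$. This is the Piola transform of a solenoidal field, so $\Phi_j\in C_{0,\sigma}^\infty(B_1)$. In $C_{jk}$ the azimuthal field is a multiple of $e_\theta$, and the radial field is a nonnegative multiple of $e_r$. In particular, $\Phi_j\cdot\Phi_k=0$ pointwise for $j\ne k$.

Let $Q=Q^\Phi$. No three tubes overlap, so for $m\le n$
\[
Q_m(0,y)=-\sum_{m'}y_{m'}^2\int(\Phi_{n+m'},\nabla)\Phi_{n+m'}\cdot\Phi_m\,dx.
\]
If $m'\ne m$, then in the relevant box $(\Phi_{n+m'},\nabla)\Phi_{n+m'}$ is parallel to $e_r$ and $\Phi_m$ to $e_\theta$. So that term vanishes. If $m'=m$, the term equals $y_m^2\int r^{-1}|\Phi_{n+m}|^2|\Phi_m|\,dx$, and this integral is positive. Thus \eqref{Qprop} holds.

\emph{Step 2: A limit form.} On $T_j$ put
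\[
\tau_j=\Phi_j/|\Phi_j|,\qquad W_j^0=\Phi_j\cdot\Delta\Phi_j/|\Phi_j|^2,
\]
and let $\tau_j=0$ outside $T_j$. Differentiating $\mathrm e^{-1/d}$ shows that $W_j^0\ge cd^{-4}-C$.

Let $\mathcal V$ consist of all $v\in H^1_{0,\sigma}(B_1)$ of the form $v=\sum_jv^j$, where $v^j=(v\cdot\tau_j)\tau_j$ and $\int W_j^0|v^j|^2dx<\infty$. Each $v^j$ lies in $H^1$, because inside a box it is the $e_r$- or $e_\theta$-component of $v$. Write $v^j=g_j\Phi_j$ on $T_j$. Then
\begin{equation}\label{ground}
\int\big(|\nabla v^j|^2+W_j^0|v^j|^2\big)dx\ge\int_{T_j}|\Phi_j|^2|\nabla g_j|^2dx.
\end{equation}
For $g_j$ of compact support in $T_j$ this is an equality, by integration by parts. The general case follows by a cut-off near $d=0$ and Fatou's lemma, since $d^{-1}v^j\in L^2$. If $g_j$ is constant, both sides vanish.

We next compute the cross terms. In $C_{jk}$ let $v^j=\alpha e_\theta$ and $v^k=\beta e_r$. Then
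\[
\nabla v^j:\nabla v^k=r^{-2}(\beta\,\partial_\theta\alpha-\alpha\,\partial_\theta\beta),\qquad \partial_\theta\alpha=-\partial_r(r\beta),
\]
where the second identity is $\nabla\cdot v=0$. Fix $\omega\in C_0^\infty(C_{jk})$ equal to $1$ near $\overline{T_j}\cap\overline{T_k}$. Integration by parts in $\theta$, and then in $r$, gives
\[
2\int\nabla v^j:\nabla v^k\,dx=4\int\frac{\omega}{r^2}\,\beta\,\partial_\theta\alpha\,dx=\int2r\,\partial_r\Big(\frac{\omega}{r^2}\Big)|v^k|^2dx.
\]
So each cross term is a bounded potential acting on the radial component. Let $W_k$ be $W_k^0$ minus the sum of these potentials over the boxes in which $k$ is radial. On $\mathcal V$ we obtain
\[
\fa_\infty(v):=\int\Big(|\nabla v|^2+\sum_jW_j|v^j|^2\Big)dx=\sum_j\int\big(|\nabla v^j|^2+W_j^0|v^j|^2\big)dx.
\]
By \eqref{ground}, $\fa_\infty\ge0$, and its kernel is exactly the span of the $\Phi_j$.

\emph{Step 3: Bounded coefficients.} For $K\geq1$ put
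\[
M^K=\sum_j\min\{W_j,K\}\,\tau_j\otimes\tau_j+K\Big(I-\sum_j\tau_j\otimes\tau_j\Big),
\]
and $\fa_K(v)=\int(|\nabla v|^2+M^Kv\cdot v)\,dx$ on $H^1_{0,\sigma}(B_1)$. The matrices $M^K$ are bounded below uniformly. The forms $\fa_K$ increase to $\fa_\infty$ on $\mathcal V$, and to $+\infty$ off $\mathcal V$.

Consequently, if $\|v_K\|_2=1$ and $\fa_K(v_K)$ is bounded, then a subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $v\in\mathcal V$, and $\fa_\infty(v)\le\liminf\fa_K(v_K)$.

Let $\lambda_1^K\le\lambda_2^K\le\cdots$ be the eigenvalues of $\fa_K$. The min-max principle gives $\lambda_N^K\le0$. Applying the compactness just stated to eigenfunctions, we find that
\[
\lambda_j^K\to0\quad(j\le N),\qquad \liminf_{K\to\infty}\lambda_{N+1}^K>0.
\]
We also find that the span $E_K$ of the first $N$ eigenfunctions has an orthonormal basis converging in $L^2$ to $(\Phi_j)$.

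\emph{Step 4: Exact tuning.} For an $N\times N$ matrix $\nu$ put
\[
E(\nu)=\sum_{j,k}\nu_{jk}\,\frac{\Phi_j\otimes\Phi_k}{\int|\Phi_j|^2|\Phi_k|^2dx}.
\]
Pointwise orthogonality gives $\dual{E(\nu)\Phi_k,\Phi_j}=\nu_{jk}$. The field $E(\nu)$ is symmetric when $\nu$ is.

Let $\nu$ be small and symmetric, and add $E(\nu)$ to $M^K$. With respect to $E_K\oplus E_K^\perp$, the resulting operator has off-diagonal blocks of norm $O(|\nu|)$. Its block on $E_K^\perp$ is bounded below by a positive constant. Its Schur complement on $E_K$ is therefore a continuous symmetric matrix function
\[
S_K(\nu)=\nu+O(|\nu|^2)+o(1)\qquad(K\to\infty),
\]
uniformly for small $\nu$. Brouwer's theorem gives symmetric $\nu_K\to0$ with $S_K(\nu_K)=0$.

Hence $M_0=M^K+E(\nu_K)$ satisfies (i). The kernel has an orthonormal basis that is bounded in $H^1$ and converges to $(\Phi_j)$ in $L^2$, hence in $L^4$ and weakly in $H^1$. So (iii) holds for large $K$. The linear map $\nu\mapsto(\dual{E(\nu)\phi_k,\phi_j})_{jk}$, on all matrices $\nu$, tends to the identity. This gives (ii).
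\end{proof}

\section{Friction of Either Sign from Small Balls}\label{sect4}

In this section we construct configurations whose linearization at $U$ approximates the Stokes operator with a given friction matrix.

\subsection{Cells with Prescribed Drag}
By the Hardy-Poincar\'e inequality we can fix $0<\eps_0\le1/8$ such that
\begin{equation}\label{HP}
\eps_0\big\||x-y|^{-1}(v-\bar v)\big\|_{L^2(\mathsf Q)}\le\tfrac18\|\nabla v\|_{L^2(\mathsf Q)}
\end{equation}
for every cube $\mathsf Q$ with center $y$, where $\bar v$ is the mean of $v$ on $\mathsf Q$.

A \emph{cell} is a field $w\in C^\infty_{0,\sigma}(\R^3\setminus\overline{B_1})$ with $|w|\le\eps_0/|x|$. Let $\dot V$ be the space of solenoidal $v\in L^6(\R^3)$ with $\nabla v\in L^2$ and $v=0$ on $B_1$. Hardy's inequality gives $\fb_w(v,v)\ge\frac12\|\nabla v\|_2^2$ on $\dot V$.

For $p\in\R^3$ put $p^\circ=p-\cS p$. By the Lax-Milgram theorem there are unique $Y_p,Z_p\in p^\circ+\dot V$ with
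\[
\fb_w(Y_p,\cdot)=0,\qquad\fb_w(\cdot,Z_p)=0\qquad\text{on }\dot V.
\]
The \emph{drag matrix} $\sD_w$ is defined by
\begin{equation}\label{drag}
\sD_wp\cdot q:=\fb_w(Y_p,Z_q)=\fb_w(Y_p,q^\circ)=\fb_w(p^\circ,Z_q).
\end{equation}
Stokes' law says that $\sD_0=6\pi I$.

\begin{lemma}\label{lem:cell}
There are cells $w_1,\dots,w_L$ with the following property. For each $m>0$ there is $C$ such that every real $3\times3$ matrix of norm at most $m$ equals $\sum_lc_l\sD_{w_l}$ with $1\le c_l\le C$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:cell}]
\emph{Step 1: One shell.} Fix $\varrho\in C_0^\infty(1,2)$ with $\int r\varrho(r)\,dr=-3$. For a unit vector $e$ and small $\beta$, the field $\hat w=\beta\varrho(|x|)\,e\times x$ is a cell. Let $\hat Y_p$ be the solution of $\fb_{\hat w}(\hat Y_p,\cdot)=0$ in the whole space, with no ball, such that $\hat Y_p-p\in L^6$ and $\nabla\hat Y_p\in L^2$. Define the matrix $\sT$ by $\sT p=\hat Y_p(0)$.

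The field $(p,\nabla)\hat w$ is solenoidal, so
\[
\hat Y_p=p-(-\Delta)^{-1}(p,\nabla)\hat w+O(\beta^2)
\]
in the Dirichlet norm. The same holds uniformly near the origin, where the remainder solves the Stokes system. Since
\[
-\int\frac{(p,\nabla)\hat w}{4\pi|x|}\,dx=-\beta\int\frac{(p\cdot x)\varrho(|x|)}{4\pi|x|^3}\,e\times x\,dx=\beta\,e\times p,
\]
we obtain
\begin{equation}\label{Texp}
\sT p=p+\beta\,e\times p+O(\beta^2|p|).
\end{equation}

\emph{Step 2: Adding a distant shell.} Let $w$ be a cell, and put $\hat w_R=R^{-1}\hat w(\cdot/R)$. For large $R$ the supports are disjoint, so $w+\hat w_R$ is a cell. We claim that
\begin{equation}\label{addshell}
\sD_{w+\hat w_R}\to\sD_w\sT\qquad(R\to\infty).
\end{equation}
Let $p'=\sT p$ and $\eta_R=\hat Y_p(\cdot/R)-p'$. Then $\eta_R\to0$ in $C^1_{loc}$. With $Y_{p'}$ the solution for the cell $w$, put
\[
\tilde Y=Y_{p'}+\eta_R-\cS\eta_R\in p^\circ+\dot V.
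\]
For $\psi\in\dot V$ we have $\fb_w(Y_{p'},\psi)=0$ and $\fb_{\hat w_R}(p'+\eta_R,\psi)=0$. Hence $|\fb_{w+\hat w_R}(\tilde Y,\psi)|$ is at most
\[
C\Big(\|\nabla\cS\eta_R\|_2+\big\||w|\,|\eta_R-\cS\eta_R|\big\|_2+\|\hat w\|_3\|Y_{p'}-p'\|_{L^6(|x|>R)}\Big)\|\nabla\psi\|_2,
\]
and the bracket tends to zero. By coercivity, the exact solution for $w+\hat w_R$ differs from $\tilde Y$ by $o(1)$ in $\dot V$. So it converges to $Y_{p'}$ in $H^1(B_4)$. The middle expression in \eqref{drag} involves only $B_4$, and \eqref{addshell} follows.

\emph{Step 3: Many shells.} Start from $w=0$ and add $k$ shells with $\beta=\alpha/k$. By \eqref{addshell}, $6\pi\sT^k$ is a limit of drag matrices. By \eqref{Texp}, $\sT^k$ tends to the rotation about $e$ by the angle $\alpha$ as $k\to\infty$. So the closure of the set of drag matrices contains $6\pi\,SO(3)$.

The group $SO(3)$ spans $\R^{3\times3}$ and has Haar mean zero. Hence $0$ is an interior point of its convex hull. The same is then true for a suitable finite set of drag matrices $\sD_{w_l}$. These matrices span $\R^{3\times3}$, and some combination of them with positive coefficients vanishes. Adding a large multiple of that combination proves the lemma.
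\end{proof}

\subsection{Homogenization}
From now until the end of Section \ref{sect6}, fix $M_0$ and $\phi_j$ as in Proposition \ref{prop:model}. Fix also a bounded matrix field $M_1$ on $B_1$, a field $g\in C_0^\infty(B_1)$, the vector $u_\infty$, and a type. Extend $M_0,M_1,\phi_j$ by zero. Constants may depend on these data, but never on the parameters $h$ and $\delta$ below. Put
\[
\Sigma=\{1\le|x|\le2\},\qquad \fb^\delta_*(v,\psi)=\int\big(\nabla v:\nabla\psi+(M_0+\delta M_1)v\cdot\psi\big)dx.
\]

\begin{proposition}\label{prop:hom}
For $0<\delta\le1$ and small $h>0$ there is a configuration $(\Omega_h,f_h,a_h,U_h)$ of the given type, depending also on $\delta$, with velocity $hu_\infty$ at infinity. With $V_h=V(\Omega_h)$ and $\fb_h=\fb_{U_h}$, it has the following properties.
\begin{enumerate}
\item[(P1)] The balls lie in $B_3$, and $U_h=hu_\infty$ outside $B_3$. For $v\in V_h$,
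\[
\big\||U_h||v|\big\|_2\le\tfrac14\|\nabla v\|_2+C\|v\|_2.
\]
\item[(P2)] As functionals on $V_h$,
\[
-\Delta U_h+\nabla\cdot(U_h\otimes U_h)=f_h-\delta^2g+\nabla\cdot F_h+k_h,
\]
where $F_h,k_h$ vanish outside $B_3$ and $\|F_h\|_2+\|k_h\|_2\le h$.
\item[(P3)] If $\Sigma'$ is a compact subset of the interior of $\Sigma$ and $h$ is small, then $\|v\|_{L^2(\Sigma')}\le Ch\|\nabla v\|_{L^2(B_2)}$ for $v\in V_h$.
\item[(P4)] Let $h\to0$ and $\delta\to\delta_*\in[0,1]$. For each $\psi\in C^\infty_{0,\sigma}(\R^3\setminus\Sigma)$ there are $\psi_h\in V_h$, supported in a fixed ball $B_R$ and bounded in $H^1$, such that $\psi_h\to\psi$ in $L^2$ and
\[
|\fb_h(v,\psi_h)-\fb_*^{\delta_*}(v,\psi)|\le o(1)\|v\|_{H^1(B_R)}\qquad\text{uniformly in }v\in V_h.
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:hom} for type {\rm(F)}]
\emph{Step 1: Construction.} Divide $\R^3$ into cubes of side $h$. From each closed cube contained in the interior of $\Sigma$, remove the concentric ball of radius $h/4$. The Poincar\'e inequality on these cubes gives (P3).

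On each closed cube contained in $B_1$, write the mean of $M_0+\delta M_1$ as $\sum_lc_l\sD_{w_l}$, using Lemma \ref{lem:cell}. Choose $L$ disjoint subcubes of side $h/L$. From the $l$-th subcube remove the concentric ball of radius $c_lh^3$. Enumerate all these subcubes by $m$. Let $y_m$, $\epsilon_m$ and $w^m$ be the corresponding center, radius and cell. There are $O(h^{-3})$ subcubes, and $h^3\le\epsilon_m\le Ch^3$.

Fix a smooth solenoidal field $b_0$ that vanishes near $\overline{B_2}$ and equals $u_\infty$ outside a compact subset of $B_3$. Define
\[
U_h=hb_0+\sum_m\epsilon_m^{-1}w^m\Big(\frac{x-y_m}{\epsilon_m}\Big).
\]
For small $h$ the $m$-th term is supported in its subcube, and its squared $L^2$-norm is $O(h^3)$. Write $v=(v-\bar v)+\bar v$ on each subcube and use \eqref{HP}. This gives (P1), even with $\frac18$ in place of $\frac14$.

The field $U_h$ vanishes near every ball. Let $g_h\in C_0^\infty(\Omega_h)$ be obtained by cutting $g$ off near the balls, so that $\|g-g_h\|_2\le h/2$. Put
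\[
f_h=-\Delta U_h+(U_h,\nabla)U_h+\delta^2g_h .
\]
Then (P2) holds with $F_h=0$ and $\|k_h\|_2\le h/2$.

\emph{Step 2: Correctors.} Let $w$ be one of the cells $w_l$. Outside the support of $w$, the field $Z_q$ solves the Stokes system with some pressure $\pi_q$. So by \cite[Section V.3]{Gal11},
\[
|\nabla^k(Z_q-q)|+|x|\,|\nabla^k\pi_q|\le C_k|q||x|^{-1-k}\qquad\text{for large }|x|.
\]
For large $R$ put $Z_q^R=q+\cS_{0,R}(Z_q-q)$. Let $G_q^R$ equal $-\Delta Z_q^R+\nabla(\chi(\cdot/R)\pi_q)$ for $3R<|x|<4R$, and zero elsewhere. Then $|G_q^R|\le C|q|R^{-3}$, and
\begin{equation}\label{corr}
\fb_w(v,Z_q^R)=\int v\cdot G_q^R\,dx
\end{equation}
for every solenoidal $v\in H^1_{loc}$ vanishing on $B_1$. Take $v=p^\circ$. On the supports of $\nabla p^\circ$ and $w$ we have $Z_q^R=Z_q$. So \eqref{drag} gives
\begin{equation}\label{corr2}
\int G_q^R\,dx=\sD_w^{T}q .
\end{equation}

\emph{Step 3: Test functions.} If $\psi$ is supported in $\{|x|>2\}$, take $\psi_h=\psi$. Since $U_h=O(h)$ there, (P4) holds.

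Let $\psi$ be supported in $B_1$. Put $q_m=\psi(y_m)$ and $R_m=h/(10L\epsilon_m)$. With the correctors of the cell $w^m$, define
\[
\zeta_m=Z^{R_m}_{q_m}\Big(\frac{x-y_m}{\epsilon_m}\Big)-q_m,\qquad
\psi_h=\psi+\sum_m\zeta_m-\sum_m\cS_{y_m,\epsilon_m}(\psi-q_m).
\]
Then $\psi_h\in V_h$. Each $\zeta_m$ is supported in its subcube, with $\|\nabla\zeta_m\|_2^2\le Ch^3$ and $\|\zeta_m\|_2^2\le Ch^7$. The last sum has $H^1$-norm $O(h^3)$. So $\psi_h$ is bounded in $H^1$ and tends to $\psi$ in $L^2$.

Moreover $\|U_h\|_{L^{6/5}(B_1)}^{6/5}\le Ch^{-3}(h^3)^{9/5}\to0$. Using this and the rescaled form of \eqref{corr}, we get
\[
\fb_h(v,\psi_h)=\int\nabla v:\nabla\psi\,dx+\int v\cdot G_h\,dx+o(1)\|v\|_{H^1(B_2)},
\]
where
\[
G_h=\sum_m\epsilon_m^{-2}G_{q_m}^{R_m}\Big(\frac{x-y_m}{\epsilon_m}\Big).
\]
The field $G_h$ is bounded in $L^\infty$. By \eqref{corr2}, its integral over the $m$-th subcube is $\epsilon_m\sD_{w^m}^T\psi(y_m)$. By the choice of the $c_l$, it follows that $G_h\rightharpoonup(M_0+\delta_*M_1)^T\psi$ in $L^2$. By Rellich's theorem the convergence is strong in the dual of $H^1(B_2)$. This proves (P4).

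For later use, note that $\|\psi_h\|_{W^{1,\infty}}\le C_h\|\psi\|_{C^2}$.
\end{proof}

\subsection{Removing the Force}
We now trade the force for a second family of balls with sliding surfaces.

\begin{proof}[Proof of Proposition \ref{prop:hom} for type {\rm(B)}]
Fix $h$ and $\delta$, and let $(\Omega,f,0,U)$ be the configuration just constructed. Consider the cubes of a grid of side $\kappa\to0$ that meet $\operatorname{supp}f$. They lie in $\Omega\cap B_3$. Let $z_m$ be their centers, and remove the balls of radius $\varkappa=\kappa^4$ about the $z_m$. Call the new domain $\Omega'$.

For $p\in\R^3$ the field
\[
S_p(x)=\frac1{8\pi}\Big\{\frac p{|x|}+\frac{(p\cdot x)x}{|x|^3}+\varkappa^2\Big(\frac p{|x|^3}-\frac{3(p\cdot x)x}{|x|^5}\Big)\Big\}
\]
is a Stokeslet of strength $p$ plus a potential dipole. It is tangent to the sphere $|x|=\varkappa$. Put $p_m=\kappa^3f(z_m)$ and
\[
W_m=\cS_{z_m,\kappa/10}\big[S_{p_m}(\cdot-z_m)\big],\qquad U'=U+\sum_m\big(W_m-\cS_{z_m,\varkappa}U\big).
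\]
Then $U'$ is smooth and solenoidal on $\overline{\Omega'}$. It vanishes on the old spheres and is tangent to the new ones.

Cutting off the pressure as in Step 2 above, we have $-\Delta W_m+\nabla\pi_m=G_m$ in $\Omega'$. Here $G_m$ is supported in the $m$-th cube and is bounded uniformly in $\kappa$. Since $W_m$ and $\pi_m$ have compact support, $G_m$ balances the point force at $z_m$, that is, $\int G_m\,dx=-p_m$. Hence $\sum_mG_m\rightharpoonup-f$ in $L^2$, and strongly in the dual of $H^1(B_3)$.

For solenoidal Lipschitz $\psi$ we have
\[
\Big\|\sum_m\cS_{z_m,\varkappa}\psi\Big\|_{H^1}^2\le C\kappa^{-3}\varkappa\|\psi\|_{W^{1,\infty}}^2=C\kappa\|\psi\|^2_{W^{1,\infty}} .
\]
Also $\|\sum_mW_m\|_{L^4(\Omega')}^4\le C\kappa^{-3}\kappa^{12}\varkappa^{-1}=C\kappa^5$. In these two bounds $C$ may depend on $f$. So $U'-U\to0$ in $L^4(\Omega')$.

Choose $\kappa=\kappa(h,\delta)$ small enough. Then (P1) persists, because $H^1\subset L^4$. Property (P2) holds with force zero, because $\sum G_m$ cancels $f$. Property (P3) is unchanged. Finally, (P4) holds with the test functions $\psi_h-\sum_m\cS_{z_m,\varkappa}\psi_h$.
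\end{proof}

\section{A Uniform Estimate for the Linearized System}\label{sect5}

In this section we consider solutions $y\in L^2(0,T;V_h)\cap C([0,T];L^2)$ of
\begin{equation}\label{lin}
\frac d{dt}\dual{y,\psi}+\fb_h(y,\psi)=-\dual{F,\nabla\psi}+\dual{k,\psi}\qquad(\psi\in V_h),
\end{equation}
where $k$ vanishes outside $B_4$. We write $c=hu_\infty$ and assume $|c|\le1$. We put
\[
\mathcal F=\sup_{0\le t\le T}\big(\|F(t)\|_\Y+\|k(t)\|_2\big).
\]

\begin{proposition}\label{prop:lin}
There are $C,\delta_0,h_0>0$ such that, for $\delta\le\delta_0$, $h\le h_0$ and every $T>0$, each solution of \eqref{lin} with $y(0)\in V_h$ satisfies
\[
\sup_{[0,T]}\|y\|_\X\le C\Big(\|y(0)\|_{H^1}+\mathcal F+\sup_{[0,T]}\sum_i|\dual{y,\phi_i}|\Big).
\]
\end{proposition}

The proof uses two lemmas.

\begin{lemma}[Smoothing]\label{lem:smooth}
{\rm(i)} $\sup_{[0,T]}\|y\|_\X\le C_T(\|y(0)\|_{H^1}+\mathcal F)$, where $C_T$ is locally bounded in $T$.

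{\rm(ii)} Let $R\ge5$ and $I=[t_0+1,t_0+2]$ with $0\le t_0\le T-2$. Then
\[
\|y\|_{L^\infty(I;H^{7/8}(B_R))}+\|y\|_{C^{1/4}(I;L^2(B_R))}+\|y\|_{L^2(I;H^1(B_R))}\le C_R\big(\|y(t_0)\|_4+\mathcal F\big).
\]
\end{lemma}

\begin{lemma}[Far field]\label{lem:far}
With $C$ independent of $T$,
\[
\sup_{[0,T]}\|y\|_\X\le C\Big(\|y(0)\|_{H^1}+\mathcal F+\sup_{[0,T]}\|y\|_{L^4(B_5)}\Big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
By (P1), the forms $\fb_h$ are uniformly bounded on $V_h$, and
\begin{equation}\label{garding}
\fb_h(v,v)\ge\tfrac14\|\nabla v\|_2^2-C\|v\|_2^2.
\end{equation}
So they generate analytic semigroups on $V_h'$, with bounds that depend only on these constants \cite[Section 3.6]{Tan}. On bounded time intervals the semigroup has norm
\begin{itemize}
\item $O(1)$ on $V_h$ and on $L^2$;
\item $O(t^{-1/2})$ from $L^2$ to $V_h$, and from $V_h'$ to $L^2$;
\item $O(t^{-1})$ from $V_h'$ to $V_h$.
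\end{itemize}
By interpolation in $\R^3$, its norm from $V_h'$ to $H^{7/8}(\R^3)$ is $O(t^{-15/16})$. By analyticity, its increment over a time $t'$ has norm $O(t'^{1/4}t^{-3/4})$ from $V_h'$ to $L^2$.

Since $H^{7/8}\subset L^2\cap L^4$, Duhamel's formula gives (i). Together with the energy estimate, it also gives (ii) with $\|y(t_0)\|_2$ in place of $\|y(t_0)\|_4$.

To obtain (ii) as stated, let $Y$ be the whole-space solution \eqref{Ydef} starting at time $t_0$, with datum $(I-\cS_{0,R})y(t_0)$ and with $F$ replaced by $F1_{\{|x|>R+1\}}$. Both data vanish on $B_{R+1}$. By \eqref{kernel}, all spatial derivatives of $Y$ and $\partial_tY$ are bounded on $B_R\times[t_0,t_0+2]$ by constant multiples of $\|y(t_0)\|_4+\mathcal F$.

The field $(I-\cS)Y$ is supported where $U_h=c$. Hence $z=y-(I-\cS)Y$ solves \eqref{lin} with the data
\[
F1_{B_{R+1}},\qquad k+(\partial_t-\Delta+(c,\nabla))\cS Y,\qquad z(t_0)=\cS_{0,R}\,y(t_0).
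\]
Since $\|z(t_0)\|_2\le C_R\|y(t_0)\|_4$, the estimate already proved applies to $z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:far}]
Let $Y$ be given by \eqref{Ydef} with $y_0=y(0)$. Let $\varphi\in C_0^\infty(\{|x|>5\})$, and put
\[
\psi(s)=\mathrm e^{(t-s)(\Delta+(c,\nabla))}P\varphi .
\]
The field $\tilde\psi=(I-\cS)\psi$ belongs to $V_h$ and is supported where $U_h=c$. So \eqref{lin} gives
\[
\frac d{ds}\dual{y,\tilde\psi}=\dual{y,(\partial_s+\Delta+(c,\nabla))\tilde\psi}-\dual{F,\nabla\tilde\psi}+\dual{k,\tilde\psi}.
\]
Integrate over $(0,t)$. The terms that contain neither $\cS$ nor $k$ add up to $\dual{y(t)-Y(t),\varphi}$. All other terms are integrals over $B_4$. Therefore
\[
|\dual{y(t)-Y(t),\varphi}|\le Cm\Big(\sup_s\|\psi(s)\|_{C^3(B_4)}+\int_0^t\|\psi(s)\|_{C^3(B_4)}\,ds\Big),
\]
where $m=\mathcal F+\sup_{[0,T]}\|y\|_{L^2(B_4)}$.

For $|x|\ge5$, $x'\in B_4$ and $s>0$, we have $|x-x'-sc|+\sqrt s\ge\frac12$. So \eqref{kernel} gives
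\[
\|\psi(s)\|_{C^3(B_4)}\le C\int G(x,t-s)|\varphi(x)|\,dx.
\]
By Lemma \ref{lem:whole}(ii), $|y(x,t)-Y(x,t)|\le Cm/|x|$ for $|x|>5$. The function $|x|^{-1}1_{\{|x|>5\}}$ has finite $\X$-norm. Lemma \ref{lem:whole}(i) now completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Suppose the estimate fails. Then there are $(h_j,\delta_j)\to0$ and solutions $y_j$ on $[0,T_j]$ such that $\sup\|y_j\|_\X=1$, while the bracket on the right-hand side tends to zero.

By Lemma \ref{lem:far}, there are times $t_j$ at which $\|y_j(t_j)\|_{L^4(B_5)}$ is bounded away from zero. By Lemma \ref{lem:smooth}(i), $t_j\to\infty$. The embedding $H^{7/8}(B_R)\subset L^4(B_R)$ is compact. So by Lemma \ref{lem:smooth}(ii), a subsequence of $y_j(t_j+\cdot)$ converges in $C_{loc}((-\infty,0];L^4_{loc})$, and weakly in $L^2_{loc}H^1_{loc}$. The limit $y$ is solenoidal and satisfies
\[
y(0)\ne0,\qquad\|y(t)\|_4\le1,\qquad\dual{y(t),\phi_i}=0.
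\]
By (P3), $y=0$ on $\Sigma$. Testing with the fields of (P4) gives
\[
\frac d{dt}\dual{y,\psi}+\fb_*^0(y,\psi)=0\qquad\text{for }\psi\in C_{0,\sigma}^\infty(\R^3\setminus\Sigma).
\]

In $B_1$, the field $y$ is a bounded solution on $(-\infty,0]$ of the evolution equation of the form in Proposition \ref{prop:model}(i). It is orthogonal to the kernel, and the rest of the spectrum is discrete and positive. Hence $y=0$ in $B_1$.

In $\Omega_2=\{|x|>2\}$, the field $y$ solves the Stokes system with zero boundary values. Let $A_2$ be the Stokes operator of $\Omega_2$, and let $\varphi\in C_{0,\sigma}^\infty(\Omega_2)$. The field $\mathrm e^{-tA_2}\varphi$ is $C^1$ in time with values in $W^{2,q}$ for all $1<q<\infty$. So it is an admissible test function. Indeed, its part $\cS\mathrm e^{-tA_2}\varphi$ can be approximated by test fields in $H^1$ with uniformly bounded supports, and the remainder in $W^{2,4/3}$. We obtain, for $s<t\le0$,
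\[
|\dual{y(t),\varphi}|=|\dual{y(s),\mathrm e^{-(t-s)A_2}\varphi}|\le\|\mathrm e^{-(t-s)A_2}\varphi\|_{4/3}.
\]
Iwashita \cite{Iwa} proved that $\|\mathrm e^{-tA_2}\varphi\|_q\le Ct^{-\frac32(\frac1p-\frac1q)}\|\varphi\|_p$ for $1<p\le q<\infty$. So the right-hand side tends to zero as $s\to-\infty$.

Finally, $y(t)$ is solenoidal in $\R^3$ and vanishes on $\Sigma$, so it belongs to $L^4_\sigma(\Omega_2)$. Hence $y=0$ in $\Omega_2$ as well. This contradicts $y(0)\ne0$.
\end{proof}

\section{Reduction to a Finite-Dimensional System}\label{sect6}

In this section we prove Theorem \ref{thm1}. We first construct approximate eigenfunctions of bounded support.

\begin{lemma}\label{lem:modes}
Fix $\delta\in(0,1]$. For small $h$ there are $\phi_j^h,\psi_j^h\in V_h$, supported in $B_4$, with $\dual{\phi_j^h,\psi_i^h}=\delta_{ij}$ and
\[
\fb_h(\phi_j^h,v)=\dual{\delta M_1\phi_j+r_j^h,v},\qquad
\fb_h(v,\psi_j^h)=\dual{v,\delta M_1^T\phi_j+s_j^h}\qquad(v\in V_h).
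\]
Here $r_j^h,s_j^h$ are supported in $B_4$ and tend to zero in $L^2$ as $h\to0$. The fields $\phi_j^h,\psi_j^h$ are bounded in $H^1$ by a constant independent of $\delta$, and they converge to $\phi_j$ in $L^4$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:modes}]
By \eqref{garding} we can fix $\lambda$, independent of $h$ and $\delta$, such that $\fb_h+\lambda$ and $\fb_*^\delta+\lambda$ are uniformly coercive in $H^1$. Let $R_h$ be the solution operator of $\fb_h+\lambda$ on $V_h$. Let $R_*$ be that of $\fb_*^\delta+\lambda$ on the solenoidal $H^1$-fields that vanish on $\Sigma$.

By (P3) and (P4), $R_hk\rightharpoonup R_*k$ in $H^1$ for each $k\in L^2$. By duality and the uniform $H^1$-bound, the same holds for the adjoints. Put
\[
\tilde\phi_j=R_h(\lambda\phi_j+\delta M_1\phi_j),\qquad\tilde\psi_j=R_h^*(\lambda\phi_j+\delta M_1^T\phi_j).
\]
Since $\phi_j$ lies in the kernel of the symmetric form $\fb_*^0$, both fields converge to $\phi_j$, weakly in $H^1$ and strongly in $L^4_{loc}$.

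In $\{3<|x|<4\}$ they solve homogeneous Oseen resolvent systems and tend to zero in $L^2$. By interior regularity, they tend to zero in every $C^k(\overline O)$, and so do their suitably normalized pressures. Therefore
\[
(\fb_h+\lambda)(\cS\tilde\phi_j,v)=\dual{\lambda\phi_j+\delta M_1\phi_j+r,v},
\]
where $r$ is supported in $\overline O$ and $\|r\|_2\to0$. The same argument applies to $\psi_j^h:=\cS\tilde\psi_j$. The matrix $(\dual{\cS\tilde\phi_j,\psi_i^h})$ tends to the identity. We take for $\phi_j^h$ the linear combinations of the $\cS\tilde\phi_j$ that are biorthogonal to the $\psi_i^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lem:quad}, Lemma \ref{lem:ops}(i) and Proposition \ref{prop:model}(iii), it suffices to realize
\[
X(\xi)=b+A\xi+Q^\phi(\xi)
\]
for given $b$, $A$, and $(M_0,\phi)$ as in Proposition \ref{prop:model}. Choose $M_1$ with $\dual{M_1\phi_j,\phi_i}=-A_{ij}$, and $g\in C_0^\infty(B_1)$ with $\dual{g,\phi_i}=b_i$.

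Fix $r$ and $\eps$. We use the configuration of Proposition \ref{prop:hom}, with $\delta$ small and then $h$ small depending on $\delta$. Constants may now depend on $r$. Set $\tau=1/\delta$, $\rho=\delta^2$, and
\[
\Pi v=\big(\delta^{-1}\dual{v,\psi_i^h}\big)_i,\qquad\iota(\xi)=\delta\sum_j\xi_j\phi_j^h.
\]

\emph{Step 1: The equations.} By (P2), $v=u-U_h$ solves \eqref{lin} with $F=-v\otimes v-F_h$ and $k=\delta^2g-k_h$. Write
\[
v(t)=\delta z(t),\qquad z(t)=\sum_j\xi_j(\delta t)\phi_j^h+y(t),\qquad\dual{y,\psi_i^h}=0.
\]
Testing with $\psi_i^h$ gives
\begin{align*}
\xi_i'={}&-\dual{z,M_1^T\phi_i+\delta^{-1}s_i^h}+\dual{z\otimes z,\nabla\psi_i^h}+\dual{g,\psi_i^h}\\
&+\delta^{-2}\big(\dual{F_h,\nabla\psi_i^h}-\dual{k_h,\psi_i^h}\big).
\end{align*}
Thus $\xi'=X(\xi)+E(\xi,y)$, where $E$ is a polynomial of degree two in $(\xi,y)$. By Lemma \ref{lem:modes}, if $h$ is small depending on $\delta$, then for $|\xi|\le r$ and $\|y\|_\X\le1$
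\begin{equation}\label{Eest}
|E|+|D_\xi E|\le C(\delta+\|y\|_\X),\qquad\|D_yE\|_{\X\to\R^N}\le C.
\end{equation}
The remainder $y$ solves \eqref{lin} with
\begin{equation}\label{ydata}
\begin{aligned}
F&=-\delta\,\big(z\otimes z+\delta^{-2}F_h\big),\\
k&=\delta\Big(g-\delta^{-2}k_h-\sum_j\xi_j'\phi_j^h-\sum_j\xi_j\big(M_1\phi_j+\delta^{-1}r_j^h\big)\Big).
\end{aligned}
\end{equation}
Its initial value is $y(0)=\delta^{-1}(\zeta-\sum_j\dual{\zeta,\psi_j^h}\phi_j^h)$. It does not depend on $\xi_0$, and $\|y(0)\|_{H^1}\le C\delta$.

Moreover,
\[
|\dual{y,\phi_i}|=|\dual{y,\phi_i-\psi_i^h}|\le o(1)\|y\|_\X\qquad(h\to0).
\]
So the last term in Proposition \ref{prop:lin} can be absorbed, both for $y$ and for the difference of two remainders.

\emph{Step 2: Proof of {\rm(R1)}.} As long as $|\xi|\le r$ and $\|y\|_\X\le1$, we have $|\xi'|\le C$ and $\|z\otimes z\|_\Y\le C\|z\|_\X^2\le C$. Then \eqref{ydata} and Proposition \ref{prop:lin} give
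\[
\|y\|_\X\le C\delta,
\]
with $C$ independent of the length of the time interval. For small $\delta$, continuity shows that this bound holds as long as $|\xi|\le r$. By \eqref{Eest}, $|e|\le C\delta$.

\emph{Step 3: Proof of {\rm(R2)}.} Consider two solutions with the same $\zeta$. Let $[\,\cdot\,]$ denote the maximum of the norm of the difference up to the current time, the norm for $y$ being that of $\X$. The two remainders have the same initial value. By \eqref{Eest}, $[\xi']\le C([\xi]+[y])$. So \eqref{ydata} and Proposition \ref{prop:lin} give
\[
[y]\le C\delta([\xi]+[y]),\qquad\text{hence}\qquad[y]\le C\delta[\xi].
\]
Using \eqref{Eest} again, we get $[e]\le C\delta[\xi]$.

Take $\delta$ so small that $C\delta\le\eps$. Then the configuration realizes $X$, but its velocity at infinity is $hu_\infty$. The scaling $u(x,t)\mapsto h^{-1}u(x/h,t/h^2)$ changes this velocity to $u_\infty$. It preserves the type, and it preserves (R1) and (R2) after rescaling $\tau,\rho,C,\Pi,\iota$. This proves Theorem \ref{thm1}.
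\end{proof}

\section{Strange Attractors}\label{sect7}

In this section we deduce Theorem \ref{thm2} from (R1) and (R2). Let $\varphi_s$ be the flow of $X$. Call a $C^1$-curve an \emph{$\eps$-solution} if $|\xi'-X(\xi)|\le\eps$. We use two standard facts.
\begin{itemize}
\item \emph{Trapping.} For each neighborhood $\mathcal N$ of $\Lambda$ there are a neighborhood $\mathcal N_1$ and $\eps>0$ such that $\eps$-solutions starting in $\mathcal N_1$ stay in $\mathcal N$. This follows from asymptotic stability.
\item \emph{Shadowing.} Given $\eta>0$, if $\mathcal N$ and $\eps$ are small, then every $\eps$-solution in $\mathcal N$ stays within $\eta$ of a reparametrized orbit in $\Lambda$. See \cite[Section 18.1]{KH} and \cite[Section 1.5]{Pil}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: Cones.} For $\xi\in\Lambda$ let $P^u(\xi)$ be the projection onto $E^u$ along $E^s\oplus\R X$. Extend it continuously, as a matrix function, to a neighborhood of $\Lambda$. Put
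\[
\mathcal C(\xi)=\{d:\ |d-P^u(\xi)d|\le|P^u(\xi)d|\}.
\]
The derivative $D\varphi_s$ expands $E^u$ exponentially and is bounded on $E^s\oplus\R X$. So there is $S>0$ with the following property. For $\xi\in\Lambda$ and $d\in\mathcal C(\xi)$, the vector $d^+=D\varphi_S(\xi)d$ satisfies, at the point $\varphi_S(\xi)$,
\[
|P^ud^+|\ge4|P^u(\xi)d|,\qquad|d^+-P^ud^+|\le\tfrac14|P^ud^+|.
\]
By continuity there are $\kappa>0$ and a bounded neighborhood $\mathcal N$ of $\Lambda$ such that
\begin{equation}\label{cone}
d^+\in\mathcal C(\xi^+),\qquad|P^u(\xi^+)d^+|\ge2|P^u(\xi)d|
\end{equation}
whenever $\xi\in\mathcal N$, $d\in\mathcal C(\xi)$, $|\xi^+-\varphi_S(\xi)|\le\kappa$, and $|d^+-D\varphi_S(\xi)d|\le\kappa|d|$.

\emph{Step 2: Proof of {\rm(i)}.} Shrink $\mathcal N$ so that shadowing applies, and let $\mathcal N_1$ be as in the trapping property. Let $\mathcal N_0\Subset\mathcal N_1$ be a small open neighborhood of $\Lambda$. Apply Theorem \ref{thm1} with a radius $r$ such that $\overline{\mathcal N}\subset\{|\xi|<r\}$, and with a small error $\eps$. Decrease $\rho$ so that $\xi_0+\Pi\zeta\in\mathcal N_1$ for $\xi_0\in\mathcal N_0$. The set
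\[
\mathcal U=\{U+\iota(\xi_0)+\zeta:\ \xi_0\in\mathcal N_0,\ \|\zeta\|_{H^1}<\rho\}
\]
is open. By (R1) and trapping, the solutions from $\mathcal U$ are global, their perturbations $v$ are bounded in $\X$, and $\xi(s)\in\mathcal N$ for all $s$. Shadowing gives (i).

\emph{Step 3: Proof of {\rm(ii)}.} Let $u_0=U+\iota(\xi_0)+\zeta\in\mathcal U$. Choose a unit vector $d_*$ in the interior of $\mathcal C(\xi_0+\Pi\zeta)$. A vector in $E^u$ at a nearby point of $\Lambda$ will do. For small $|\theta|$ put
\[
u_0^\theta=U+\iota(\xi_0+\theta d_*)+\zeta .
\]
Fix two parameters $\theta,\theta'$. Write $\xi=\xi^\theta$, $d=\xi^{\theta'}-\xi^\theta$, and $m(s)=\max_{[0,s]}|d|$. By (R2),
\begin{equation}\label{dest}
|d'-DX(\xi)d|\le(\eps+Cm)m.
\end{equation}
Put $d_k=d(kS)$, $m_k=m(kS)$, and $p_k=|P^u(\xi(kS))d_k|$. Gronwall's inequality gives $m_{k+1}\le Cm_k$. If $m_k\le\sigma$, it also gives
\begin{equation}\label{step}
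|d(kS+s)-D\varphi_s(\xi(kS))d_k|\le C(\eps+\sigma)m_k\qquad(0\le s\le S).
\end{equation}
Let $C_1=\sup\{\|D\varphi_s(\xi)\|:\xi\in\mathcal N,\ 0\le s\le S\}$ and $C_2=2C_1+1$. We claim that, as long as $m_k\le\sigma$,
\[
d_k\in\mathcal C(\xi(kS)),\qquad m_k\le C_2p_k,\qquad p_k\ge2^kp_0.
\]
This holds for $k=0$, since $d_0=(\theta'-\theta)d_*$. Suppose it holds for $k$. Then $|d_k|\le2p_k$ and $p_k\le C|d_k|$. If $\eps$ and $\sigma$ are small, the right-hand side of \eqref{step} is at most $\min\{\kappa|d_k|,p_k\}$. So \eqref{cone} applies and gives the cone condition and $p_{k+1}\ge2p_k$. Also, by \eqref{step},
\[
m_{k+1}\le\max\{m_k,\ 2C_1p_k+p_k\}\le C_2p_k\le C_2p_{k+1}.
\]
This proves the claim. Hence $m_k\ge\min\{\sigma,c\,2^k|\theta-\theta'|\}$ for all $k$. This is (ii) with $\mu=(\log2)/S$, after decreasing $c$.

\emph{Step 4: Proof of {\rm(iii)}.} The perturbations $v$ are uniformly bounded in $L^4$, which is a subcritical space. By the usual smoothing estimates for the Stokes semigroup in $L^q$, they are uniformly bounded in $W^{1,4}(\Omega)$ and uniformly H\"older continuous in $L^4(\Omega)$ for $t\ge1$. Hence the closure $\mathcal T$ of
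\[
\{u(t+\cdot):\ u(0)\in\mathcal U,\ t\ge1\}
\]
in $C_{loc}([0,\infty);L^2_{loc}(\overline\Omega))$ is a compact metrizable space of solutions.

The time shifts $\Theta_t$ act continuously on $\mathcal T$, and $\mathcal A=\bigcap_{t\ge0}\Theta_t\mathcal T$. So $\mathcal A$ is compact, attracts $\mathcal T$ uniformly, and satisfies $\Theta_t\mathcal A=\mathcal A$. The last property extends its elements to negative times.

Every invariant measure of $\Theta_1$ on $\mathcal T$ is carried by $\mathcal A$. By the variational principle \cite[Section 4.5]{KH}, $\Theta_1$ has the same topological entropy on $\mathcal A$ and on $\mathcal T$.

Take a short subarc of one of the arcs in (ii). By \eqref{dest}, no two of its solutions separate by $\sigma$ before time $t=1$. By (ii), for large integers $T$ it contains at least $c'\mathrm e^{\mu T/\tau}$ data, with $c'>0$, whose observables separate pairwise by $\sigma$ at some time in $[1,T]$. The map $\Pi$ is continuous on $L^2_{loc}(\overline\Omega)$. So these data give $(T,\sigma')$-separated subsets of $\mathcal T$, for a fixed $\sigma'>0$. The topological entropy is therefore at least $\mu/\tau$. This proves Theorem \ref{thm2}.
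\end{proof}

\end{document}
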